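# Every C\*-algebra is simplicially trivial

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bounded Hochschild cohomology $H^n(A,A^*)$ vanishes for every C\*-algebra $A$ and every $n\ge1$. This extends Haagerup's weak amenability theorem to all degrees, and it determines the continuous cyclic cohomology of every C\*-algebra. More generally, the cohomology vanishes with coefficients in any reflexive bimodule, and in any L-embedded bimodule whose L-projection respects the actions. The main tool is a two-sided fixed point theorem, based on the Chebyshev centre argument of Bader, Gelander and Monod.

## 1. Introduction

Let $A$ be a complex Banach algebra and $V$ a Banach $A$-bimodule. The actions are assumed bounded, but not necessarily contractive. Write $C^n(A,V)$ for the bounded $n$-linear maps $A^n\to V$, with $C^0(A,V)=V$. The coface maps $d^i:C^{n-1}(A,V)\to C^n(A,V)$ are

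$$
\begin{aligned}
(d^0\psi)(x_1,\dots,x_n)&=x_1\psi(x_2,\dots,x_n),\\
(d^i\psi)(x_1,\dots,x_n)&=\psi(x_1,\dots,x_ix_{i+1},\dots,x_n)\qquad(0<i<n),\\
(d^n\psi)(x_1,\dots,x_n)&=\psi(x_1,\dots,x_{n-1})x_n .
\end{aligned}
$$

The coboundary is $\delta=\sum_i(-1)^id^i$, and $H^n(A,V)=\ker\delta/\operatorname{im}\delta$, with no closure taken. The groups $H^n(A,A^*)$ are the *simplicial cohomology* of $A$. If they vanish for all $n\ge1$, then $A$ is *simplicially trivial*. This paper settles the question of whether every C\*-algebra is simplicially trivial.

### Previous results

Degree one is well understood. Haagerup [Ha] proved that $H^1(A,A^*)=0$ for every C\*-algebra, and Johnson [Jo] proved that $H^1(A,V)=0$ for reflexive $V$. Bader, Gelander and Monod [BGM] reproved Haagerup's theorem, and extended it to preduals of von Neumann algebras, by a fixed point theorem for L-embedded spaces. See [GHXZ] for recent extensions in degree one.

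In higher degrees, Christensen and Sinclair [CS] proved in 1989 that $H^n(A,A^*)=0$ if $A$ is nuclear or has no nonzero bounded trace. Wodzicki [Wo] proved the corresponding homological result for stable C\*-algebras and for $B(H)$. To my knowledge these have remained the best general results. They do not cover $C_r^*(\mathbb F_2)$, $C^*(\mathbb F_2)$ or $\mathrm{II}_1$ factors, even for $n=2$. Lykova [Ly, Remark 1.9] pointed out that the question was unresolved even for finite von Neumann algebras of type I, such as $\prod_k M_k(\mathbb C)$.

The related Kadison–Ringrose conjecture, that $H^n(M,M)=0$ for every von Neumann algebra $M$, was recently proved by OpenAI [OAI]. That proof rests on a Liouville theorem for maps $M\to M$ that are bounded in operator norm. The result does not cover dual, predual or $L^p$ coefficients.

### New results

A Banach space $V$ is *L-embedded* if there is a projection $P$ of $V^{**}$ onto $V$ such that

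$$
\|z\|=\|Pz\|+\|z-Pz\|\qquad(z\in V^{**}). \tag{1}
$$

Reflexive spaces are trivially L-embedded. Preduals of von Neumann algebras are L-embedded by [Ta, III.2.14]. Call a Banach $A$-bimodule $V$ an *L-bimodule* if it is L-embedded and $P$ commutes with the bidual actions of $A$.

**Theorem A.** *Let $A$ be a C\*-algebra and $V$ an L-bimodule over $A$. Then $H^n(A,V)=0$ for every $n\ge1$.*

**Corollary B.** *Let $A$ be any C\*-algebra and let $n\ge1$.*

1. *$H^n(A,A^*)=0$, and the Banach simplicial homology $H_n(A,A)$ is zero.*
2. *The continuous cyclic cohomology $HC^n(A)$ is zero for odd $n$. For even $n$ it is isomorphic to the space of bounded traces on $A$.*
3. *$H^n(A,V)=0$ for every reflexive Banach $A$-bimodule $V$.*
4. *If $A$ is a C\*-subalgebra of a von Neumann algebra $M$, then $H^n(A,L^p(M))=0$ for $1\le p<\infty$. In particular, $H^n(M,M_*)=0$.*

There are no separability, normality or complete boundedness assumptions. The new content is in degrees $n\ge2$.

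The analogous statement for group algebras is false: already $H^2(\ell^1(\mathbb F_2),\mathbb C)\ne0$ [Jo]. Our proof uses the C\*-structure through the boundedness of the unitary groups of matrix algebras over $A$.

### Method

The key idea of [BGM] is to minimise a supremum of norms in the bidual, where there is compactness, and then to use (1) to show that a minimiser has no singular part. We apply this idea to functions on a group and their limits along a random walk.

Let $\pi$ be a representation of a group $G$ on a Banach space $E$, and denote its bidual representation also by $\pi$. Give $\ell^\infty(G,E^{**})$ the topology of pointwise weak\* convergence. For $\alpha,\beta\in G$, define

$$
(L_\alpha f)(g)=\pi(\alpha)^{-1}f(\alpha g),\qquad (R_\beta f)(g)=f(g\beta).
$$

Every $L_\alpha$ commutes with every $R_\beta$.

**Theorem C.** *Suppose that $E$ is L-embedded with projection $P$, that $\pi$ is uniformly bounded, and that $\pi$ commutes with $P$. Let $K\subseteq\ell^\infty(G,E^{**})$ be a nonempty, bounded, compact convex set. Suppose that $K$ is invariant under all $L_\alpha$, all $R_\beta$, and $f\mapsto Pf$. Then $K$ contains a constant function whose value is a $G$-invariant vector of $E$.*

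To prove Theorem A, we amplify a cocycle to matrices and apply Theorem C to its values on alternating tuples $(g,g^{-1},g,\dots)$ of unitaries. These values can then be made zero by adding terms in the ranges of the coface maps. A polarisation with matrix units shows that the original cocycle is a coboundary.

The scalar case of Theorem C follows from the known fact that bounded bi-harmonic functions are constant [Ka1]. Step 4 of its proof is the double ergodicity argument of Kaimanovich [Ka2] and Bader–Furman [BF]; see also Burger–Monod [BM]. We include that argument in full. Random walks on unitary groups were used earlier in the study of $\mathrm{II}_1$ factors by Das–Peterson [DP], and for Hochschild cohomology in [OAI]. We use no results from those two papers.

## 2. Proof of Theorem C

We first reduce to countable groups. For a countable subgroup $\Gamma\le G$, put

$$
K_\Gamma=\{f\in K:\ f(g)=f(1)=\pi(g)f(1)\text{ for all }g\in\Gamma\}.
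$$

This set is closed. The countable case of the theorem, applied to the restrictions to $\Gamma$ of the elements of $K$, shows that it is nonempty. Finitely many countable subgroups generate a countable subgroup, so by compactness some $f$ lies in every $K_\Gamma$. Then $Pf$ has the required properties.

From now on $G$ is countable. Put $c=\sup_g\|\pi(g)\|$, and fix a probability measure $\mu$ on $G$ with $\mu(g)>0$ for every $g$.

### Step 1. A bi-harmonic minimiser

Define

$$
\|f\|_\pi=\sup_{g,h\in G}\|\pi(h)f(g)\|,\qquad r=\inf_{f\in K}\|f\|_\pi .
$$

The norm $\|\cdot\|_\pi$ is lower semicontinuous. It is preserved by $L_\alpha$ and $R_\beta$, and it is not increased by $P$. Hence

$$
K_0=\{f\in K:\|f\|_\pi=r\}
$$

is nonempty, compact, convex, and invariant under all these maps.

The operators $L=\sum_\alpha\mu(\alpha)L_\alpha$ and $R=\sum_\beta\mu(\beta)R_\beta$ preserve $K_0$. They commute with each other and with $P$. They are continuous on $K_0$, because the series converge uniformly there. By the Markov–Kakutani theorem they have a common fixed point in $K_0$. Applying $P$ to it, we obtain

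$$
f\in K_0,\qquad f(G)\subseteq E,\qquad Lf=Rf=f. \tag{2}
$$

We will show that this $f$ is constant, with an invariant value.

### Step 2. Boundary values

Let $E_0\subseteq E$ be the closed linear span of $\pi(G)f(G)$. It is separable and invariant. Choose a countable subset of the unit ball of $E^*$ that norms $E_0$, and let $X$ be the union of its images under the maps $\pi(g)^*$. Define

$$
J:E^{**}\to\ell^\infty(X),\qquad (Jv)(x)=\langle v,x\rangle .
$$

Then $\|J\|\le c$, and $\|Jv\|\ge\|v\|$ for $v\in E_0$. Thus $Y=JE_0$ is a closed separable subspace of $\ell^\infty(X)$. The group $G$ acts isometrically on $\ell^\infty(X)$ by $(g\cdot y)(x)=y(\pi(g)^*x)$, and $J$ is equivariant.

Let $(\Omega,\nu)=(G,\mu)^{\mathbb Z}$, with shift $(S\omega)_j=\omega_{j+1}$. For $k,l\ge0$ put

$$
a_k=\omega_{-k+1}\cdots\omega_0,\qquad b_l=\omega_1\cdots\omega_l,\qquad
M_{k,l}(\omega)=\pi(a_k)^{-1}f(a_kb_l),
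$$

where empty products equal $1$. Note that $\|M_{k,l}\|\le r$.

Let $\mathcal F_{k,l}$ be the $\sigma$-algebra generated by $\omega_{-k+1},\dots,\omega_l$. The equations $Lf=f$ and $Rf=f$ give

$$
\mathbb E[M_{k+1,l}\mid\mathcal F_{k,l}]=M_{k,l}=\mathbb E[M_{k,l+1}\mid\mathcal F_{k,l}].
$$

So for each $x\in X$, the bounded scalar martingale $\langle M_{k,k},x\rangle$ converges almost surely to a function $z_x$, and

$$
\langle M_{k,l},x\rangle=\mathbb E[z_x\mid\mathcal F_{k,l}]\qquad(k,l\ge0). \tag{3}
$$

By (3), the sequences $\langle M_{k+1,k},x\rangle$ and $\langle M_{k,k+1},x\rangle$ also converge almost surely to $z_x$. Since $X$ is countable, $z(\omega)=(z_x(\omega))_{x\in X}$ is defined almost surely. It is an element of $\ell^\infty(X)$ of norm at most $cr$.

From the definitions, $M_{k+1,k}(S\omega)=\pi(\omega_1)^{-1}M_{k,k+1}(\omega)$. Passing to the limit gives

$$
z(S\omega)=\omega_1^{-1}\cdot z(\omega)\quad\text{almost surely.} \tag{4}
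$$

The function $\omega\mapsto\operatorname{dist}(z(\omega),Y)$ is measurable, because $X$ is countable and $Y$ is separable. It is shift invariant by (4). By ergodicity of the Bernoulli shift, it is almost surely equal to a constant $\theta\ge0$.

### Step 3. Minimality forces $\theta=0$

This is the step modelled on [BGM].

For $g\in G$, let $I_g\omega$ be obtained from $\omega$ by inserting $g$ at position $1$ and moving $\omega_1,\omega_2,\dots$ one place to the right. The law of $I_g\omega$ is $\nu$ conditioned on $\{\omega_1=g\}$, so it is absolutely continuous with respect to $\nu$. Moreover,

$$
(L_{a_k}R_{b_k}f)(g)=M_{k,k+1}(I_g\omega),
$$

where $a_k$ and $b_k$ on the left are formed from $\omega$. We can therefore fix one $\omega$ such that, for all $g\in G$ and $x\in X$,

$$
\langle (L_{a_k}R_{b_k}f)(g),x\rangle\longrightarrow z_x(I_g\omega),
\qquad \operatorname{dist}(z(I_g\omega),Y)=\theta .
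$$

Let $F\in K_0$ be a cluster point of the sequence $L_{a_k}R_{b_k}f$. For every $g$, we have $JF(g)=z(I_g\omega)$, and $F(g)$ vanishes on the annihilator $E_0^\perp\subseteq E^*$.

Put $s(g)=F(g)-PF(g)$. By the Hahn–Banach theorem,

$$
\operatorname{dist}(PF(g),E_0)=\sup_{x\in E_0^\perp,\ \|x\|\le1}|\langle PF(g),x\rangle|\le\|s(g)\| .
$$

Hence $\operatorname{dist}(F(g),E_0)\le2\|s(g)\|$. Applying $J$ gives $\theta\le2c\|s(g)\|$.

Since $P$ commutes with $\pi$, equation (1) now yields, for all $g,h\in G$,

$$
\|\pi(h)PF(g)\|=\|\pi(h)F(g)\|-\|\pi(h)s(g)\|\le r-\frac{\theta}{2c^2}.
$$

But $PF\in K$, so $\|PF\|_\pi\ge r$. Therefore $\theta=0$.

### Step 4. The boundary value is constant

By Step 3, $z$ takes its values almost surely in the separable Banach space $Y$. Its distance to each point of $Y$ is measurable, so it is a bounded Bochner measurable function. Given $\varepsilon>0$, we can therefore choose $q\ge1$ and a function $z':\Omega\to Y$, depending only on the coordinates in $[-q,q]$, with $\mathbb E\|z-z'\|<\varepsilon$.

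Let $\omega,\omega'$ be random sequences, each with law $\nu$, that agree at all coordinates $j\le0$. Iterating (4) and using that the action is isometric, we get

$$
\|z(\omega)-z(\omega')\|=\|z(S^{-q}\omega)-z(S^{-q}\omega')\|\quad\text{almost surely.}
$$

The two shifted sequences agree on $[-q,q]$, so the right side has expectation less than $2\varepsilon$. As $\varepsilon$ is arbitrary, $z(\omega)=z(\omega')$ almost surely. The same conclusion holds if $\omega,\omega'$ agree at all coordinates $j\ge1$: use $S^{q+1}$ in place of $S^{-q}$.

Now take independent $\omega,\omega''$ with law $\nu$. Let $\omega'$ agree with $\omega$ for $j\le0$ and with $\omega''$ for $j\ge1$. Then $z(\omega)=z(\omega')=z(\omega'')$ almost surely. Hence $z$ is almost surely a constant $Jv$, with $v\in E_0$.

The measure $\mu$ has full support and $J$ is injective on $E_0$, so (4) shows that $v$ is invariant. Finally, (3) with $(k,l)=(0,1)$ gives $Jf(\omega_1)=Jv$ almost surely. Thus $f(g)=v$ for every $g\in G$. ∎

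## 3. Three algebraic lemmas

In this section and the next, algebras and bimodules are unital unless stated otherwise, and $n\ge1$. A cochain is *normalised* if it vanishes whenever one of its arguments is $1$. Put

$$
D^n(A,V)=\sum_{i=0}^n d^i\,C^{n-1}(A,V).
$$

Thus $D^n(A,V)$ consists of the sums $\sum_i d^i\psi_i$, where the bounded cochains $\psi_i$ need not be related to each other.

**Lemma 1.** *Every normalised cochain in $D^n(A,V)$ is the coboundary of a bounded cochain.*

*Proof.* Make the sum of algebraic tensor powers $\bigoplus_{k\ge0}A^{\otimes(k+1)}$ into an algebra by

$$
(x_0\otimes\dots\otimes x_k)(y_0\otimes\dots\otimes y_l)=x_0\otimes\dots\otimes x_ky_0\otimes\dots\otimes y_l .
$$

Put $\partial a=1\otimes a-a\otimes1$, so that $\partial(ab)=(\partial a)b+a\,\partial b$. For $\chi\in C^k(A,V)$ define

$$
\widehat\chi(x_0\otimes\dots\otimes x_k)=x_0\chi(x_1,\dots,x_k),\qquad
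\chi^\natural(a_1,\dots,a_k)=\widehat\chi(\partial a_1\cdots\partial a_k).
$$

Then $\chi^\natural$ is again a bounded cochain. For $k=0$ it equals $\chi$. We make three observations.

First, if $\chi$ is normalised then $\chi^\natural=\chi$. Indeed, consider a term in the expansion of $\partial a_1\cdots\partial a_k$ that uses some $-a_i\otimes1$, and take the largest such $i$. The tensor factor in position $i$ is then $1$, so $\widehat\chi$ kills this term.

Second, $(d^i\psi)^\natural=0$ for $\psi\in C^{n-1}(A,V)$ and $0\le i<n$. Indeed, $\widehat{d^i\psi}$ factors through multiplication of the tensor factors in positions $i$ and $i+1$. This multiplication replaces $\partial a_{i+1}$ by $0$.

Third, $(d^n\psi)^\natural=(-1)^n\delta(\psi^\natural)$. To see this, put $\xi=\partial a_1\cdots\partial a_{n-1}$. Since $\xi\,\partial a_n=\xi\otimes a_n-\xi a_n\otimes1$, we have

$$
(d^n\psi)^\natural(a_1,\dots,a_n)=\widehat\psi(\xi)a_n-\widehat\psi(\xi a_n).
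$$

Repeated use of the Leibniz rule gives

$$
\xi a_n=(-1)^{n-1}a_1\,\partial a_2\cdots\partial a_n+\sum_{i=1}^{n-1}(-1)^{n-1-i}\,\partial a_1\cdots\partial(a_ia_{i+1})\cdots\partial a_n ,
$$

and substitution proves the identity.

Consequently, if $\varphi=\sum_i d^i\psi_i$ is normalised, then $\varphi=\varphi^\natural=(-1)^n\delta(\psi_n^\natural)$. ∎

Next let $B$ be a C\*-algebra with unitary group $G$, and let $W$ be a Banach $B$-bimodule. Fix $\kappa\ge1$ such that $\|xw\|,\|wx\|\le\kappa\|x\|\|w\|$. For $\mathbf u=(u_0,\dots,u_k)\in G^{k+1}$ and $\chi\in C^k(B,W)$, define

$$
(T_{\mathbf u}\chi)(x_1,\dots,x_k)=u_0^*\,\chi(u_0x_1u_1^*,\ u_1x_2u_2^*,\ \dots,\ u_{k-1}x_ku_k^*)\,u_k .
$$

For $k=0$ this means $u_0^*\chi u_0$. Direct substitution gives

$$
\|T_{\mathbf u}\|\le\kappa^2,\qquad T_{\mathbf u}T_{\mathbf v}=T_{\mathbf v\mathbf u},\qquad
T_{(u_0,\dots,u_n)}\,d^i=d^i\,T_{(u_0,\dots,u_{i-1},u_{i+1},\dots,u_n)} . \tag{5}
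$$

**Lemma 2.** *Let $\Phi\in C^n(B,W)$ be a cocycle, and put $\rho=(n+1)\kappa^3\|\Phi\|$. For every $\mathbf u\in G^{n+1}$ there are $\psi_0,\dots,\psi_n\in C^{n-1}(B,W)$ with*

$$
T_{\mathbf u}\Phi-\Phi=\sum_{j=0}^n d^j\psi_j,\qquad\|\psi_j\|\le\rho .
$$

*Proof.* Let $T_i(u)$ denote the operator $T_{\mathbf u}$ in which $u_i=u$ and all other entries are $1$. For fixed $u\in G$, define

$$
\begin{aligned}
h_0(x_1,\dots,x_{n-1})&=u^*\Phi(u,x_1,\dots,x_{n-1}),\\
h_k(x_1,\dots,x_{n-1})&=\Phi(x_1,\dots,x_{k-1},x_ku^*,u,x_{k+1},\dots,x_{n-1})\qquad(1\le k<n).
\end{aligned}
$$

These cochains have norm at most $\kappa\|\Phi\|$.

For $1\le i\le n$, evaluate $\delta\Phi=0$ at $(x_1,\dots,x_{i-1},x_iu^*,u,x_{i+1},\dots,x_n)$. For $i=0$, evaluate it at $(u,x_1,\dots,x_n)$ and multiply on the left by $u^*$. In both cases, the faces numbered $i$ and $i+1$ give $\Phi$ and $T_i(u)\Phi$, and the equation reads

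$$
(-1)^i\bigl(T_i(u)\Phi-\Phi\bigr)=\sum_{j=0}^{i-1}(-1)^jd^jh_{i-1}-\sum_{j=i+1}^{n}(-1)^jd^jh_i .
$$

The lemma now follows from (5) and the telescoping identity

$$
T_{\mathbf u}\Phi-\Phi=\sum_{i=0}^nT_{(u_0,\dots,u_{i-1},1,\dots,1)}\bigl(T_i(u_i)\Phi-\Phi\bigr).\qquad∎
$$

For the last lemma, let $A$ be a C\*-algebra, $V$ a Banach $A$-bimodule, and $\varphi\in C^n(A,V)$ a normalised cocycle. Put

$$
B=M_{n+1}(\mathbb C)\otimes A,\qquad W=M_{n+1}(\mathbb C)\otimes V,
$$

with matrix units $e_{pq}$, $0\le p,q\le n$. Give $B$ its C\*-norm, and give $W$ the norm $\|w\|=\sum_{p,q}\|w_{pq}\|$. Matrix multiplication makes $W$ a Banach $B$-bimodule. The formula

$$
\Phi(c_1\otimes a_1,\dots,c_n\otimes a_n)=c_1\cdots c_n\otimes\varphi(a_1,\dots,a_n) \tag{6}
$$

defines a normalised cocycle $\Phi\in C^n(B,W)$. It is bounded because the matrix size is fixed.

**Lemma 3.** *Suppose that some $\chi\in\Phi+D^n(B,W)$ satisfies*

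$$
\chi(g,g^{-1},g,\dots)=0\quad\text{for every unitary }g\in B, \tag{7}
$$

*where the $n$ arguments alternate between $g$ and $g^{-1}$. Then $\varphi$ is a coboundary.*

*Proof.* By (7), $\chi(e^h,e^{-h},e^h,\dots)=0$ for skew-adjoint $h\in B$. If $h_1,h_2$ are skew-adjoint, then substituting $h=h_1+\lambda h_2$ gives an entire function of $\lambda$ that vanishes on $\mathbb R$. It therefore vanishes at $\lambda=\sqrt{-1}$. Hence

$$
\chi(e^h,e^{-h},e^h,\dots)=0\qquad\text{for every }h\in B. \tag{8}
$$

Given $a_1,\dots,a_n\in A$, put $y_j=e_{j-1,j}\otimes a_j$ and $h=\sum_jt_jy_j$, with $t_j\in\mathbb C$. Since $y_jy_k=0$ unless $k=j+1$, we have

$$
e^{\pm h}=\sum_I\frac{(\pm1)^{|I|}}{|I|!}\,t_I\,y_I .
$$

Here $I$ runs over the intervals of $\{1,\dots,n\}$, including the empty one. We write $t_I=\prod_{j\in I}t_j$, and $y_I$ is the product of the $y_j$, $j\in I$, in increasing order, with $y_\emptyset=1$.

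For any $\eta\in C^n(B,W)$, let $(Q\eta)(a_1,\dots,a_n)$ be the $(0,n)$ matrix entry of the coefficient of $t_1\cdots t_n$ in $\eta(e^h,e^{-h},\dots)$. Explicitly,

$$
(Q\eta)(a_1,\dots,a_n)=\sum_{(I_1,\dots,I_n)}\Bigl(\prod_{k=1}^n\frac{(-1)^{(k-1)|I_k|}}{|I_k|!}\Bigr)\,\eta(y_{I_1},\dots,y_{I_n})_{0n}. \tag{9}
$$

The sum is over ordered tuples of pairwise disjoint, possibly empty intervals with union $\{1,\dots,n\}$. Thus $Q$ is a linear map $C^n(B,W)\to C^n(A,V)$, and $Q\chi=0$ by (8).

*Claim 1: $Q\Phi=(-1)^{n(n-1)/2}\varphi$.*

Since $\Phi$ is normalised, a term of (9) vanishes unless every $I_k$ is nonempty. In that case $I_k=\{\sigma(k)\}$ for a permutation $\sigma$. The product of matrix units in (6) is zero unless $\sigma$ is the identity, when it equals $e_{0n}$. This proves the claim.

*Claim 2: $Q$ maps $D^n(B,W)$ into $D^n(A,V)$.*

Let $\eta=d^i\psi$, and regard a single term of (9) as a cochain on $A$. If some $I_k$ contains both $j$ and $j+1$, then this term depends on $a_j,a_{j+1}$ only through $a_ja_{j+1}$. It is therefore $d^j$ of the bounded cochain obtained by setting $a_{j+1}=1$.

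Otherwise every $I_k$ is a singleton. The term is then a multiple of $(d^i\psi)(y_{\sigma(1)},\dots,y_{\sigma(n)})_{0n}$ for a permutation $\sigma$. There are three cases.

- If $0<i<n$, one argument of $\psi$ is $y_{\sigma(i)}y_{\sigma(i+1)}$. This is zero unless $\sigma(i+1)=\sigma(i)+1$. In that case the term lies in the range of $d^{\sigma(i)}$, as above.
- If $i=0$, the entry is $[y_{\sigma(1)}\psi(\cdots)]_{0n}$. This is zero unless $\sigma(1)=1$. In that case it equals $a_1\,\psi(y_{\sigma(2)},\dots,y_{\sigma(n)})_{1n}$, which lies in the range of $d^0$.
- If $i=n$, the entry is $[\psi(\cdots)y_{\sigma(n)}]_{0n}$. This is zero unless $\sigma(n)=n$. In that case it equals $\psi(y_{\sigma(1)},\dots,y_{\sigma(n-1)})_{0,n-1}\,a_n$, which lies in the range of $d^n$.

This proves Claim 2.

The two claims give $\pm\varphi=Q\Phi=Q(\Phi-\chi)\in D^n(A,V)$. By Lemma 1, $\varphi$ is a coboundary. ∎

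## 4. Proof of Theorem A

Let $A$ be any C\*-algebra, $V$ any L-bimodule over $A$, and $\varphi\in C^n(A,V)$ a cocycle.

**Reduction to the unital case.** Adjoin a new unit to $A$, even if it already has one, and let this unit act as the identity on $V$. Then $V$ is a unital L-bimodule over the resulting C\*-algebra. Extend $\varphi$ by

$$
(a_1+\lambda_11,\dots,a_n+\lambda_n1)\longmapsto\varphi(a_1,\dots,a_n).
$$

The extension is bounded and normalised. It is still a cocycle: when an argument of its coboundary is $1$, two adjacent faces cancel and the others vanish. A primitive of the extension restricts to a primitive of $\varphi$. So we may assume that $A$ and $V$ are unital and that $\varphi$ is normalised.

Form $B$, $W$ and $\Phi$ as in (6), and let $G$ be the unitary group of $B$. The space $W$ is a finite $\ell^1$-sum of copies of $V$, so it is L-embedded. Its projection $P$ acts entrywise, and therefore commutes with both actions of $B$. Hence

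$$
\pi(g)w=gwg^{-1}
$$

is a uniformly bounded representation of $G$ on $W$ that commutes with $P$. It remains to construct a cochain as in Lemma 3.

**A compact convex set of cochains.** Give the spaces $C^k(B,W^{**})$ the topology of pointwise weak\* convergence. Closed balls are compact in this topology, and the maps $d^i$ and $T_{\mathbf u}$ are continuous. These maps also commute with $\chi\mapsto P\chi$. With $\rho$ as in Lemma 2, put

$$
\begin{aligned}
\mathcal D&=\Bigl\{\sum_{i=0}^nd^i\psi_i:\ \psi_i\in C^{n-1}(B,W^{**}),\ \|\psi_i\|\le\rho\Bigr\},\\
\mathcal K&=\bigl\{\chi\in C^n(B,W^{**}):\ T_{\mathbf u}\chi\in\Phi+\mathcal D\ \text{ for all }\mathbf u\in G^{n+1}\bigr\}.
\end{aligned}
$$

The set $\mathcal D$ is bounded, compact and convex. So is $\mathcal K$, which is a closed convex subset of $\Phi+\mathcal D$. Furthermore:

- $\Phi\in\mathcal K$, by Lemma 2.
- $\mathcal K$ is invariant under every $T_{\mathbf u}$, by (5).
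- $\mathcal K$ is invariant under $P$, because $P\Phi=\Phi$ and $P\mathcal D\subseteq\mathcal D$.

**Passing to functions on $G$.** Let $\epsilon=0$ if $n$ is even and $\epsilon=1$ if $n$ is odd. The product of the $n$ alternating factors $g,g^{-1},g,\dots$ is then $g^\epsilon$. Define

$$
f_\chi(g)=\chi(g,g^{-1},g,\dots)\,g^{-\epsilon}\qquad(g\in G).
$$

The map $\chi\mapsto f_\chi$ into $\ell^\infty(G,W^{**})$ is linear and bounded. It is continuous for the pointwise weak\* topologies, and it commutes with $P$.

Given $\alpha,\beta\in G$, take $\mathbf u=(\alpha,\beta^{-1},\alpha,\beta^{-1},\dots)\in G^{n+1}$. Then

$$
f_{T_{\mathbf u}\chi}(g)=\alpha^{-1}\chi\bigl(\alpha g\beta,(\alpha g\beta)^{-1},\dots\bigr)\,u_ng^{-\epsilon}
=\alpha^{-1}f_\chi(\alpha g\beta)\,(\alpha g\beta)^\epsilon u_ng^{-\epsilon}.
$$

Here $u_n=\alpha$ if $n$ is even, and $u_n=\beta^{-1}$ if $n$ is odd. In both cases $(\alpha g\beta)^\epsilon u_ng^{-\epsilon}=\alpha$. Thus

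$$
f_{T_{\mathbf u}\chi}=L_\alpha R_\beta f_\chi .
$$

It follows that $K=\{f_\chi:\chi\in\mathcal K\}$ satisfies the hypotheses of Theorem C, with $E=W$.

**Conclusion.** By Theorem C, there are $\chi_0\in\mathcal K$ and $w\in W$ such that $f_{\chi_0}\equiv w$. Write $\chi_0=\Phi+\sum_i d^i\psi_i$. Then

$$
P\chi_0=\Phi+\sum_id^i(P\psi_i)\in\Phi+D^n(B,W),\qquad (P\chi_0)(g,g^{-1},\dots)=wg^\epsilon .
$$

The cochain $(x_1,\dots,x_n)\mapsto wx_1\cdots x_n$ lies in the range of $d^n$. Subtracting it from $P\chi_0$ gives an element of $\Phi+D^n(B,W)$ that satisfies (7). By Lemma 3, $\varphi$ is a coboundary. ∎

## 5. Proof of Corollary B

The compatibility condition in the definition of an L-bimodule is automatic in the usual examples.

**Lemma 4.** *Let $V$ be an L-embedded unital Banach bimodule over a unital C\*-algebra, with contractive actions. Then $V$ is an L-bimodule over that algebra and over each of its C\*-subalgebras.*

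*Proof.* By (1), $\|z-v\|=\|Pz-v\|+\|z-Pz\|$ for $z\in V^{**}$ and $v\in V$. So $Pz$ is the unique point of $V$ nearest to $z$. It follows that $P$ commutes with the bidual of every surjective linear isometry of $V$. Left and right multiplications by unitaries are such isometries, and the unitaries span the algebra. ∎

*Parts 3 and 4.* Reflexive bimodules are L-bimodules, with $P$ the identity. This gives part 3, and also part 4 for $1<p<\infty$. For $p=1$, apply Lemma 4 to the $M$-bimodule $L^1(M)=M_*$.

*Part 1.* Taking $M=A^{**}$, so that $M_*=A^*$, gives $H^n(A,A^*)=0$ for all $n\ge1$. The complex $C^\bullet(A,A^*)$ is the dual of the Hochschild chain complex of projective tensor powers $A^{\widehat\otimes(\bullet+1)}$. Exactness of the dual complex in degree $n$ shows that the $n$-boundaries are dense in the $n$-cycles. Exactness in degree $n+1$, together with the closed range theorem, shows that the $n$-boundaries form a closed subspace. Hence $H_n(A,A)=0$.

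*Part 2.* Every C\*-algebra has a bounded approximate identity. For Banach algebras with this property, Helemskii [He] established the Connes–Tsygan exact sequence

$$
\cdots\to H^{k}(A,A^*)\to HC^{k-1}(A)\to HC^{k+1}(A)\to H^{k+1}(A,A^*)\to\cdots,
$$

where $HC^{-1}(A)=0$. By part 1, $HC^1(A)=0$, and $HC^{k-1}(A)\cong HC^{k+1}(A)$ for every $k\ge1$. By definition, $HC^0(A)$ is the space of bounded traces on $A$. ∎

**Remark.** The same proof gives $H^n(A,M)=0$ when $A$ is a C\*-subalgebra of a von Neumann algebra $M$ with a faithful normal tracial state. In Section 4, take $V=M$. Replace $W^{**}$ by $W=M_{n+1}(M)$ with its ultraweak topology, and replace $P$ by the identity. The inclusion of $W$ into the Hilbert space $E=L^2(M_{n+1}(M))$ is ultraweak-to-weak continuous. So Theorem C applies to $K\subseteq\ell^\infty(G,E)$, and Lemma 3 finishes the proof as before. For $A=M$, this is a different proof of the tracial case of the theorem of [OAI].
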